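\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{question}[theor]{Question}
\theoremstyle{definition}
\newtheorem{rems}[theor]{Remarks}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
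\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Macrodispersion in 2D Darcy flows]{Macrodispersion in 2D Darcy flows:\\ tracers and plumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A solute carried by a steady Darcy flow through a random aquifer is expected to spread diffusively along the mean flow, even without molecular diffusion. This prediction of Gelhar, Axness and Dagan dates from the early 1980s and rests on weak-disorder expansions. We prove it in the plane, for smooth log-normal conductivities with short-range correlations and arbitrary variance. A tracer converges to a non-degenerate Brownian motion along the mean flow, its transverse variance grows logarithmically, and a plume in a single typical aquifer follows the macrodispersion equation. The main difficulties are that the tracer could linger in stagnant zones and that the streamline it follows depends on the medium at all scales. We overcome them by making the invertibility of corrected harmonic coordinates quantitative, and by exploiting area-preserving deformations of the underlying white noise.
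\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A solute transported by groundwater spreads much faster than molecular diffusion would allow. The accepted explanation goes back to Gelhar and Axness~\cite{GA} and Dagan~\cite{Dagan}: the fluctuations of the Darcy velocity should by themselves produce a Fickian diffusion on large scales, called \emph{macrodispersion}. This prediction is at the basis of stochastic hydrogeology. It was derived by expanding in the variance of the log-conductivity, and to our knowledge it has not been proved for any fixed positive variance.

There are three obstacles. The solute could be trapped, or delayed for very long times, where the flow nearly stagnates. The velocity solves an elliptic equation, so it has long-range correlations even if the medium does not. Finally, a particle in a steady planar flow keeps its value of the stream function forever, so its motion has no apparent renewal structure.

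Our starting point is an idea of Duerinckx and Gloria~\cite{DG}. In order to homogenize the 2D Euler equations, they observed that corrected harmonic coordinates are invertible in the plane, by the theory of Alessandrini and Nesi~\cite{AN01,AN18}, and that this prevents the associated flows from trapping anything. We turn this into a quantitative tool and use it to prove the macrodispersion law in the plane, in its two usual forms:
\begin{enumerate}[\quad(1)]
\item an invariance principle for one tracer in a random aquifer;
\smallskip\item an effective diffusion equation for a plume in one realization of the aquifer.
\end{enumerate}
These are stated in Sections~\ref{sec:tracer} and~\ref{sec:plume}. Section~\ref{sec:method} explains the method and what remains open.

\subsection{Dispersion of a tracer}\label{sec:tracer}
We use the standard log-normal model. Let $\xi$ be a white noise on $\R^2$, let $k$ be a real even function in the Schwartz class $\Sc$ with positive Fourier transform, and set
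\[G:=k*\xi,\qquad a:=e^{G},\qquad b:=e^{-G}.\]
This includes the Gaussian covariance model, isotropic or not, with any variance. The Darcy flow with conductivity $a$ and unit mean velocity is the stationary field $u$ such that
\begin{equation}\label{eq:darcy}
\Div u=0,\qquad u=a\nabla p,\qquad\E[u]=e_1,
\end{equation}
where $-p$ is the hydraulic head. More precisely, $u=\nabla^\bot\psi:=(\partial_2\psi,-\partial_1\psi)$, where the stream function $\psi=x_2+\varphi$ is the corrected harmonic coordinate for $b$: it solves $\Div(b\nabla\psi)=0$, and $\nabla\varphi$ is stationary, centered and of finite energy. We normalize $p(0)=\psi(0)=0$. The field $u$ is smooth and grows sublinearly, so the tracer
\[\dot X(t)=u(X(t)),\qquad X(0)=0,\]
is defined for all $t\in\R$. For $L\ge0$, let $T_L$ be the first time $t\ge0$ with $X_1(t)=L$. Previous work on the behavior of $X$ falls into three groups.
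\begin{enumerate}[---]
\item At first order in $\Var G$, Dagan~\cite{Dagan} found that the longitudinal variance grows linearly and the transverse variance logarithmically. The vanishing of the transverse dispersion coefficient beyond first order was argued in~\cite{ADK}, and simulations support a Fickian limit for large variances~\cite{DBE}. Such a limit is not automatic: it fails in stratified media~\cite{MM}.
\smallskip\item The rigorous central limit theorems that we know of for tracers in random flows need molecular diffusion or decorrelation in time, see~\cite{FK,KLO}, or else a small parameter. In particular, Kesten and Papanicolaou~\cite{KP} treat steady, rapidly mixing flows in the limit of small fluctuations around a constant drift. None of these results applies to~\eqref{eq:darcy}.
\smallskip\item Transport by corrector fields is homogenized in~\cite{DG} on the advective time scale, where dispersion is invisible. In random media that result is conditional on a unique ergodicity property, which we do not use.
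\end{enumerate}
Our first result involves no small parameter.

\begin{theor}[Dispersion of a tracer]\label{th:tracer}
There is a constant $\bar D\in(0,\infty)$, depending only on~$k$, such that the following hold.
\begin{enumerate}[(i)]
\item \emph{Longitudinal spreading:} for all $\eta>0$ and $t\ge1$,
\[\E[X_1(t)]=t,\qquad|\Var X_1(t)-2\bar Dt|\le C_\eta\, t^{\frac34+\eta}.\]
\item \emph{Invariance principle:} as $\e\downarrow0$, the process $t\mapsto\e X(t/\e^2)-te_1/\e$ converges in law in $C(\R_+;\R^2)$ to $(2\bar D)^{1/2}\mathsf B_t\,e_1$, where $\mathsf B$ is a standard real Brownian motion.
\smallskip\item \emph{Transverse spreading:} for all large $L$,
\[\tfrac1C\log L\le\E[X_2(T_L)^2]\le C\log L.\]
\end{enumerate}
\end{theor}

\begin{rems}\
\begin{enumerate}[(a)]
\item \emph{Breakthrough curves:}\\
By Lemma~\ref{lem:time} below, the arrival times are asymptotically Gaussian too: $n^{-1/2}(T_n-n)$ converges in law to $\mathcal N(0,2\bar D)$.
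\smallskip\item \emph{Input from homogenization:}\\
We take from quantitative homogenization only the corrector bounds of Clozeau, Gloria and Qi~\cite{CGQ}. The upper bound in~(iii) follows quickly from them. The substance of the theorem is in~(i), (ii) and the positivity of $\bar D$.
\end{enumerate}
\end{rems}

\subsection{Spreading of a plume}\label{sec:plume}
Theorem~\ref{th:tracer} averages over the medium, whereas in practice there is only one aquifer. It is customary to assume that a wide plume samples enough streamlines for the two points of view to agree. To formulate this, we take $c^\circ\in L^2(\R^2)$ and consider the transport equation in diffusive scaling,
\begin{equation}\label{eq:transport}
\partial_tc_\e+\tfrac1\e u(\tfrac x\e)\cdot\nabla c_\e=0,\qquad c_\e|_{t=0}=c^\circ.
\end{equation}

\begin{theor}[Macrodispersion equation]\label{th:plume}
For all $t>0$ and $\phi\in L^2(\R^2)$,
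\[\int_{\R^2}c_\e\big(t,x+\tfrac t\e e_1\big)\phi(x)\,dx~\xrightarrow{\e\downarrow0}~\int_{\R^2}\bar c(t,x)\phi(x)\,dx\qquad\text{in mean square},\]
where $\bar c$ is the deterministic solution of
\[\partial_t\bar c=\bar D\,\partial_1^2\bar c,\qquad\bar c|_{t=0}=c^\circ.\]
\end{theor}

Since~\eqref{eq:transport} conserves the $L^2$ norm and $\bar D>0$, the convergence cannot be strong in space.

\subsection{Method and open problems}\label{sec:method}
The first obstacle is removed by the following quantitative version of the invertibility theorem of~\cite[Section~4]{DG}. That theorem is qualitative and does not cover unbounded coefficients such as $e^G$.

\begin{theor}[Quantitative invertibility]\label{th:invert}
Almost surely, $(p,\psi)$ is a diffeomorphism of $\R^2$. Moreover, $\E[|u(0)|^{-q}]<\infty$ for all $q<\infty$.
\end{theor}

The tracer thus runs through the whole curve $\{\psi=0\}$, and the time $s_j$ that it spends near $\{x_1=j\}$ is a smooth functional of the noise. This functional is far from local. The noise at distance $d$ shifts the streamline by about $1/d$, which is not square integrable in the plane.

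The second idea is that such shifts do not matter on average. We drag the noise in a ball of radius $R$ by an area-preserving flow. This does not change its law, but it moves the medium across the streamline at speed $1+O(1/R)$, which gains a factor $1/R$ in all conditional sensitivities. The argument recalls the deformations used to prove translation invariance of planar Gibbs measures, e.g.~\cite{Richthammer}. It shows that the noise outside a thin strip around the streamline does not bias the travel time. Revealing the strip from left to right then produces a martingale.

We do not compute $\bar D$, and we do not treat rough fields such as the exponential covariance model. Above all, the method is planar, and the following remains open.

\begin{question}
Does a tracer in a three-dimensional log-normal Darcy flow satisfy an invariance principle? If so, is the transverse dispersion coefficient positive?
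\end{question}

\subsection*{Notation}
\begin{enumerate}[---]
\item We set $\jb x:=1+|x|$, $B(x):=B_1(x)$ and $z_j:=je_1$. We write $\|\cdot\|_q$ for the $L^q$ norm in probability, and $\Fc_A$ for the $\sigma$-algebra generated by $\xi|_A$.
\item The exponent $\eta>0$ is arbitrarily small. The letter $\Cc$ denotes a random variable with bounded moments of all orders, which may depend on $\eta$.
\item For a smooth random field $h$ and a deterministic function $m$, we write $h\preceq m$ if $\big\|\|h\|_{C^n(B(x))}\big\|_q\le C_{n,q}\,m(x)$ for all $n,q,x$. Such bounds can be multiplied, and $h\preceq1$ implies $|h(x)|\le\Cc\jb x^\eta$. Random variables are regarded as constant fields.
\item Given a large parameter $L$, we write $h\prec m$ or $h=O_\prec(m)$ if $h\preceq L^\eta m$ for all $\eta>0$. This is preserved by taking maxima over polynomially many variables.
\item For a fixed $\theta\in(0,\frac12]$, on which constants may depend, we set $\Jc:=\Z\cap[\theta L,L/\theta]$. We let $U_r$ be the open $r$-neighborhood of the segment $[\theta L,L/\theta]\times\{0\}$.
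\end{enumerate}

\section{Sensitivity of travel times}\label{sec:sens}
In this section we estimate how travel times depend on the noise. We use Theorem~\ref{th:invert}, Proposition~\ref{prop:green} and Lemma~\ref{lem:path}. They are proved in Section~\ref{sec:invert} from Proposition~\ref{prop:CGQ} alone.

\subsection{Correctors and their derivatives}
For $e\in\R^2$, let $\psi_e$ be the corrected harmonic coordinate for $b$ with mean gradient $e$. Define its conjugate by $\nabla p_e=b\nabla^\bot\psi_e$, and set
\[F_e:=(p_e,\psi_e),\qquad F_e(0)=0,\qquad\bar F_e:=\E[\nabla F_e].\]
Thus $F:=F_{e_2}=(p,\psi)$. We have $\det\bar F_e=e\cdot\bar be$, where $\bar b$ is the homogenized matrix, which is positive definite.

\begin{prop}[Clozeau--Gloria--Qi~\cite{CGQ}]\label{prop:CGQ}
For $|e|=1$, we have $\nabla F_e\preceq1$ and $F_e(x)-\bar F_ex\preceq\log^{1/2}(2+|x|)$.
\end{prop}

Indeed, the two components of $F_e(x)-\bar F_ex$ are, up to sign and additive constants, the flux corrector and the corrector. All moments of their local averages are bounded by $C_q\log^{1/2}(2+|x|)$ in~\cite{CGQ}. The above form follows from stationarity and interior regularity. Here and below, the constants of interior regularity have all moments: the equation reads $\triangle\psi_e=\nabla G\cdot\nabla\psi_e$, so they are polynomial in local norms of $G$.

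We also need bounds on the Green function, in the spirit of~\cite{MO,BGO}. For a smooth vector field $f$ with $\int a|f|^2<\infty$, consider the unique solution of
\begin{equation}\label{eq:w}
\Div(b\nabla w)=\Div f,\qquad\int_{\R^2}b|\nabla w|^2<\infty,\qquad w(0)=0.
\end{equation}

\begin{prop}\label{prop:green}
For each $n\ge0$ there is a stationary field $\Kc_n$ with finite moments such that, almost surely, for all $f$ and $x$,
\begin{equation}\label{eq:green}
\|\nabla w\|_{C^n(B(x))}\le\Kc_n(x)\sum_{y\in\Z^2}\jb{x-y}^{-2}\Kc_n(y)\|f\|_{C^{n+1}(B(y))}.
\end{equation}
If $f$ is random and $f\preceq m$, then
\[\nabla w\preceq\sum_{y\in\Z^2}\jb{x-y}^{-2}m(y),\qquad w\preceq\sum_{y\in\Z^2}\kappa(x,y)m(y),\qquad\kappa(x,y):=\frac{\jb x}{\jb y\jb{x-y}}.\]
\end{prop}

For $j\in\Jc$ we set $\kappa_j(y):=\kappa(z_j,y)\log(2+|y|)$. Then
\begin{equation}\label{eq:kappa}
\int_{\R^2}\kappa_j^2\prec1,\qquad\sum_{x\in\Z^2}\kappa(z_j,x)\jb{x-y}^{-2}\prec\kappa_j(y).
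\end{equation}
To check the second bound, divide the summand by $\kappa(z_j,y)$. The result is at most $(\jb{x-y}^{-1}+\jb x^{-1})(\jb{x-y}^{-1}+\jb{x-z_j}^{-1})$, whose sum over $|x|\le2(|y|+j)$ is logarithmic. For larger $x$, the result is at most $C(|y|+j)^2|x|^{-4}$.

By Lemma~\ref{lem:path}, $\psi$ depends smoothly on perturbations $G\mapsto G+g$ with $g\in\Sc$. Its derivative $\partial_g\psi$ solves~\eqref{eq:w} with $f=bg\nabla\psi$. We write $D_y$ for the derivative of a functional of $\xi$ in the direction of the Dirac mass at $y$. On functionals of $G$, it equals $\partial_{k_y}$ with $k_y:=k(\cdot-y)$. In particular, Proposition~\ref{prop:green} yields
\begin{equation}\label{eq:wy}
w_y:=D_y\psi\preceq\kappa(x,y),\qquad\nabla w_y\preceq\jb{x-y}^{-2}.
\end{equation}
The functionals $Y$ to which we apply Gaussian calculus are smooth along such perturbations and satisfy $\|Y\|_q+\int\|D_yY\|_q^2\,dy<\infty$ for all $q$. Hence $DY$ is their Malliavin derivative, see~\cite[Chapter~5]{Bogachev}. For $A'\subset A$ and $q\ge2$, the Gaussian Poincar\'e inequality in the variables $\xi|_{A\setminus A'}$ and Minkowski's inequality give
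\begin{equation}\label{eq:poincare}
\big\|\E[Y|\Fc_A]-\E[Y|\Fc_{A'}]\big\|_q^2\le C_q\int_{A\setminus A'}\big\|\E[D_yY|\Fc_A]\big\|_q^2\,dy.
\end{equation}
This type of sensitivity calculus is standard in stochastic homogenization, see e.g.~\cite{GNO}.

\subsection{Integrals along the streamline}
By Theorem~\ref{th:invert}, Proposition~\ref{prop:CGQ}, stationarity and the Sobolev embedding,
\[|u|^{-1}\preceq1,\qquad\nu:=\nabla\psi/|\nabla\psi|^2\preceq1.\]
The level set $\{\psi=0\}=F^{-1}(\R\times\{0\})$ is a single curve without stagnation points, so it coincides with the trajectory $X(\R)$. Its intersection with a vertical slab is compact. For a smooth $h$ supported in such a slab and for $i\ge0$, we set $[h]_i:=\int h\,\delta^{(i)}(\psi)\,dx$, where $\delta^{(i)}$ is the $i$th derivative of the Dirac mass. By the coarea formula and an integration by parts,
\[[h]_0=\int_\R h(X(t))\,dt,\qquad[h]_{i+1}=-[\Div(h\nu)]_i.\]
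For any derivative $\partial$ with respect to the medium, we have
\begin{equation}\label{eq:rule}
\partial[h]_i=[\partial h]_i+[h\,\partial\psi]_{i+1}.
\end{equation}

\begin{lem}\label{lem:line}
The total time $\tau_z$ spent by $X$ in $B(z)$ satisfies $\tau_z\preceq1$, uniformly in $z$. If $|j|\le CL$, if $h$ is supported in $\{|x_1-j|\le1\}$, and if $h\prec\Phi\jb{x-z_j}^N$ for a number $\Phi$ and a fixed $N$, then $\int_\R|h(X(t))|\,dt\prec\Phi$ and $[h]_i\prec\Phi$ for each $i$.
\end{lem}

\begin{proof}
Since $\frac d{dt}p(X)=b|u|^2(X)>0$, we have $\tau_z\le\operatorname{osc}_{B(z)}p\,/\inf_{B(z)}b|u|^2\preceq1$. Moreover, $\tau_z=0$ unless $|z_2|\le1+\sup_{B(z)}|\varphi|$. By Proposition~\ref{prop:CGQ} and Markov's inequality,
\[\|\tau_z\|_q\le C_{q,N}\big(\jb{z_2}^{-1}\log(2+|z|)\big)^{N+2}.\]
Summing $\tau_z\sup_{B(z)}|h|$ over $z\in\Z^2$ gives the claim for $i=0$. The other cases follow since $\nu\preceq1$.
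\end{proof}

Choose $\chi\in C_c^\infty((-1,1))$ with $\chi\ge0$ and $\sum_{j\in\Z}\chi(\cdot-j)=1$. Set $\chi_j(x):=\chi(x_1-j)$ and
\[s_j:=[\chi_j]_0,\qquad s_j':=[\chi_j]_1,\qquad s_j'':=[\chi_j]_2.\]
Thus $s_j$ is a residence time, and $s_j'$, $s_j''$ are its derivatives when a constant is added to $\psi$. For a set of integers $I$, we write $\chi_I$, $S_I$, $S_I'$ for the sums of $\chi_j$, $s_j$, $s_j'$ over $j\in I$, and we set $\bar S_I:=S_I-\E[S_I]$.

\subsection{Dragging the medium across the streamline}
Fix a divergence-free field $v_\circ\in C_c^\infty(B_1(0))^2$ with $v_\circ(0)=e_2$. Given $j\in\Jc$ and $1\le R\le\theta L/2$, let $\Theta_s$ be the flow of $v:=v_\circ((\cdot-z_j)/R)$. Note that $v$ vanishes near the origin. For a functional $Y$, define
\[\Xi Y:=\tfrac d{ds}Y(\xi\circ\Theta_s)\big|_{s=0}.\]
This makes sense because $\xi\circ\Theta_s-\xi$ has compact support, so that $G$ is perturbed by a Schwartz function. As $\Theta_s$ preserves area, $\xi\circ\Theta_s$ is a white noise, and it agrees with $\xi$ outside $B_R(z_j)$. Taking conditional expectations in $Y(\xi\circ\Theta_1)-Y(\xi)=\int_0^1(\Xi Y)(\xi\circ\Theta_s)\,ds$, we obtain for integrable $Y$ and $\Xi Y$,
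\begin{equation}\label{eq:ward}
\E[\Xi Y|\Fc_A]=0\qquad\text{whenever }A\cap B_R(z_j)=\varnothing.
\end{equation}
The next lemma says that, in the frame of the dragged medium, the stream function near $z_j$ decreases at nearly unit rate.

\begin{lem}\label{lem:drag}
The field $\zeta:=\Xi\psi-v\cdot\nabla\psi$ satisfies, uniformly in $j$, $R$ and $y\in\R^2$,
\[\zeta+1\prec R^{-1}\jb{x-z_j},\qquad D_y\zeta(z_j)\prec R^{-1}\kappa_j(y).\]
\end{lem}

\begin{proof}
We derive an equation for $\zeta$, differentiate it, and compute the mean.

\step1 Equation for $\zeta$.\\
We have $\Xi G=v\cdot\nabla G+\rho$, where
\[\rho(x):=\int(v(y)-v(x))\cdot\nabla k(x-y)\,\xi(dy).\]
Since $\Div v=0$ and $\Div(b\nabla\psi)=0$, a direct computation gives
\[\Div\big(b\nabla(v\cdot\nabla\psi)\big)=\Div\big(b\,(v\cdot\nabla G)\nabla\psi+b\,(\nabla v+\nabla v^T)\nabla\psi\big).\]
We subtract this from the equation for $\Xi\psi=\partial_{\Xi G}\psi$. As $v(0)=0$, we find that $\zeta$ solves~\eqref{eq:w} with
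\[f=bH\nabla\psi,\qquad H:=\rho\operatorname{Id}-\nabla v-\nabla v^T.\]
The derivatives of $v$ are $O(1/R)$ and $k$ decays rapidly, so $H\preceq R^{-1}\jb{(x-z_j)/R}^{-3}$. Proposition~\ref{prop:green} yields $\nabla\zeta\prec R^{-1}$.

\step2 Sensitivity of $\zeta$.\\
Differentiating the equation, we see that $D_y\zeta$ solves~\eqref{eq:w} with
\[f=b\big(k_y(\nabla\zeta-H\nabla\psi)+(D_y\rho)\nabla\psi+H\nabla w_y\big),\]
where $D_y\rho(x)=(v(y)-v(x))\cdot\nabla k(x-y)$. By Step~1 and~\eqref{eq:wy}, we have $f\prec R^{-1}\jb{x-y}^{-2}$. Proposition~\ref{prop:green} and~\eqref{eq:kappa} give the stated bound on $D_y\zeta(z_j)$.

\step3 Conclusion.\\
By Step~2, \eqref{eq:kappa} and~\eqref{eq:poincare}, we have $\zeta(z_j)-\E[\zeta(z_j)]\prec R^{-1}$. By~\eqref{eq:ward}, $\E[\Xi\psi(z_j)]=0$, so that $\E[\zeta(z_j)]=-\E[\partial_2\psi]=-1$. It remains to integrate the bound $\nabla\zeta\prec R^{-1}$.
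\end{proof}

Let $Y,Y'$ be polynomials in the variables $s_i,s_i',s_i''$, and let $j\in\Jc$. We call the pair $(Y,Y')$ \emph{local at $j$} if $Y,Y'\prec1$ and if, for all $y\in\R^2$ and $1\le R\le\theta L/2$,
\begin{equation}\label{eq:local}
D_yY=w_y(z_j)\,Y'+O_\prec(\jb{y-z_j}^{-2}),\qquad\Xi Y=-Y'+O_\prec(R^{-1}).
\end{equation}
In words, the distant noise acts on $Y$ mainly by shifting the streamline. Since $\jb{y-z_j}^{-2}\le\kappa(z_j,y)$, a local pair satisfies $D_yY\prec\kappa_j(y)$. By the Leibniz rule, $(Y^2,2YY')$ is local if $(Y,Y')$ is.

\begin{lem}\label{lem:local}
Let $j\in\Jc$.
\begin{enumerate}[(i)]
\item The pairs $(s_j,s_j')$ and $(s_j',s_j'')$ are local at $j$. So is $\ell^{-4}(\bar S_I,S_I')$, if $I\subset\Jc$ is an interval of $\ell$ integers containing $j$.
\smallskip\item Let $(Y,Y')$ be local at $j$, let $1\le R\le\theta L/2$, and let $A\cap B_R(z_j)=\varnothing$. Then
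\[\E[D_yY|\Fc_A]\prec R^{-1}\kappa_j(y)\qquad\text{for all }y\in A.\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $h=\chi_i$ and $n\in\{0,1\}$, rule~\eqref{eq:rule} and the identity $\delta^{(n+1)}(\psi)\,v\cdot\nabla\psi=\Div(v\,\delta^{(n)}(\psi))$ give
\[D_y[h]_n=[hw_y]_{n+1},\qquad\Xi[h]_n=[h\zeta]_{n+1}-[v_1\partial_1h]_n.\]
By~\eqref{eq:wy}, we have $w_y-w_y(z_j)\preceq\jb{x-z_j}^3\jb{y-z_j}^{-2}$. Both $\zeta+1$ and $v_1$ are $O_\prec(R^{-1}\jb{x-z_j})$. Lemma~\ref{lem:line} then gives~\eqref{eq:local} for $([\chi_i]_n,[\chi_i]_{n+1})$, with errors multiplied by $\jb{i-j}^3$. We take $i=j$, or we sum over $i\in I$.

(ii) Since $|y-z_j|\ge R$ and $j\ge R$, we have $\jb{y-z_j}^{-2}\le2R^{-1}\kappa(z_j,y)$. It is therefore enough to bound $\E[w_y(z_j)Y'|\Fc_A]$. Applying~\eqref{eq:ward} to $w_y(z_j)Y$ and using~\eqref{eq:local}, we get
\[\E[w_y(z_j)Y'|\Fc_A]=\E[Y\,\Xi w_y(z_j)|\Fc_A]+O_\prec(R^{-1}\kappa_j(y)).\]
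As $y$ lies outside the support of $v$, the derivatives $D_y$ and $\Xi$ commute. Hence
\[\Xi w_y(z_j)=\partial_2w_y(z_j)+D_y\zeta(z_j)\prec R^{-1}\kappa_j(y),\]
by~\eqref{eq:wy} and Lemma~\ref{lem:drag}.
\end{proof}

\section{Macrodispersion}\label{sec:macro}
We now prove Theorem~\ref{th:tracer}(i)--(ii) and Theorem~\ref{th:plume}, except for the positivity of $\bar D$. Intervals such as $[m,n)$ are understood as sets of integers when they index sums.

\subsection{Concentration of travel times}
The gain in Lemma~\ref{lem:local}(ii) is strong enough to be summed over scales.

\begin{prop}\label{prop:conc}
Let $I\subset\Jc$, let $(Y_j,Y_j')$ be local at $j$ uniformly in $j\in I$, and set $Y_I:=\sum_{j\in I}Y_j$. Then, for $1\le r\le\theta L/2$,
\[Y_I-\E[Y_I]\prec|I|^{\frac12},\qquad\E[Y_I|\Fc_{U_r^c}]-\E[Y_I]\prec(|I|/r)^{\frac12}.\]
\end{prop}

\begin{proof}
For $R\le\theta L/2$ and $y\in U_R$, the norm $|y|$ is comparable to $L$, so that $\kappa_j(y)\prec\jb{y_1-j}^{-1}$. Young's inequality gives
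\begin{equation}\label{eq:young}
\int_{U_R}\Big(\sum_{j\in I}\kappa_j\Big)^2\prec R|I|.
\end{equation}
Set $E_R:=\E[Y_I|\Fc_{U_R^c}]$. We apply~\eqref{eq:poincare} and Lemma~\ref{lem:local}(ii) with $A=U_R^c$. If $2R\le\theta L/2$, we take $A'=U_{2R}^c$ and obtain from~\eqref{eq:young} that $E_R-E_{2R}\prec(|I|/R)^{1/2}$. If $\theta L/4<R\le\theta L/2$, we take $A'=\varnothing$ and obtain from~\eqref{eq:kappa} that $E_R-\E[Y_I]\prec|I|/L$. Summing over $R=r,2r,4r,\ldots$ proves the second bound.

For the first one, we take $r=1$ and note that $Y_I-E_1\prec|I|^{1/2}$, by~\eqref{eq:poincare}, \eqref{eq:young} and $D_yY_j\prec\kappa_j(y)$.
\end{proof}

Applied to $s_j'$, this produces cancellations in the sensitivity of $S_I$.

\begin{lem}\label{lem:cancel}
For every interval $I\subset\Jc$ and all $|y|\ge\theta L/4$,
\[S_I'\prec|I|^{\frac12},\qquad D_yS_I\prec\jb{d}^{-\frac12},\qquad\text{where }d:=\min_{j\in I}|y-z_j|.\]
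\end{lem}

\begin{proof}
By~\eqref{eq:ward} and~\eqref{eq:local} with $R=\theta L/2$, we have $\E[s_j']\prec1/L$. The first bound then follows from Proposition~\ref{prop:conc}. Next, \eqref{eq:local} gives
\[D_yS_I=\sum_{j\in I}w_y(z_j)s_j'+O_\prec(\jb d^{-1}).\]
Let $j_0\in I$ realize the minimum $d$, and sum by parts on each side of $j_0$. The partial sum of the $s'_i$ between $j_0$ and $j$ is $O_\prec(\jb{y-z_j}^{1/2})$. By~\eqref{eq:wy} and the assumption on $y$, we have $w_y(z_j)\preceq\jb{y-z_j}^{-1}$ and $w_y(z_{j+1})-w_y(z_j)\preceq\jb{y-z_j}^{-2}$. Hence
\[D_yS_I\prec\jb d^{-\frac12}+\sum_{j\in I}\jb{y-z_j}^{-\frac32}\le C\jb d^{-\frac12}.\qedhere\]
\end{proof}

\subsection{Martingale approximation}
Given $1\le r\le\theta L/2$, we first reveal the noise outside $U_r$, and then the noise in $U_r$ from left to right:
\[\Gc:=\Fc_{U_r^c},\qquad\Gc_n:=\Fc_{U_r^c\cup\{y_1<n\}},\qquad M_n:=\E[S_\Jc|\Gc_n].\]

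\begin{prop}\label{prop:mart}
For all $m\le n$ in $\Jc$,
\[M_n-M_m=\bar S_{[m,n)}+O_\prec\Big(r^{\frac12}+\big(\tfrac{n-m}r\big)^{\frac12}\Big).\]
\end{prop}

\begin{proof}
With $I:=[m,n)$, we decompose
\begin{multline*}
M_n-M_m-\bar S_I=\big(\E[S_{\Jc\setminus I}|\Gc_n]-\E[S_{\Jc\setminus I}|\Gc_m]\big)-\big(S_I-\E[S_I|\Gc_n]\big)\\
-\big(\E[S_I|\Gc_m]-\E[S_I|\Gc]\big)-\E[\bar S_I|\Gc].
\end{multline*}
The last term is bounded by Proposition~\ref{prop:conc}. We apply~\eqref{eq:poincare} to the other three. The first involves $D_yS_{\Jc\setminus I}$ for $y\in U_r$ with $m\le y_1<n$. The second and third involve $D_yS_I$ for $y\in U_r$ with $y_1\ge n$ or $y_1<m$. In each case, Lemma~\ref{lem:cancel} bounds the derivative by $\jb{\dist(y_1,\{m,n\})}^{-1/2}$. The square of this function has integral at most $Cr\log L$ over $U_r$.
\end{proof}

\subsection{From travel times to displacements}
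Since $u$ is stationary, integrable and divergence-free, the environment seen from the tracer, $t\mapsto G(X(t)+\cdot)$, is a stationary process~\cite{PS}. Therefore the two processes
\[Z(t):=X_1(t)-t,\qquad N(t):=\int_0^t(\Div\nu)(X(s))\,ds\]
have stationary increments, and $\E[Z(t)]=0$. The process $N$ is only needed in Section~\ref{sec:lower}.

\begin{lem}\label{lem:time}
For all $s,t\in\R$, we have $|X_2(t)|\le\Cc\jb t^\eta$ and
\begin{equation}\label{eq:holder}
|Z(t)-Z(s)|+|N(t)-N(s)|\le\Cc\jb{t-s}^{\frac12}(\jb s+\jb t)^\eta.
\end{equation}
Moreover, for all $m\le n$ in $\Jc$,
\begin{equation}\label{eq:ZS}
n-T_n=Z(n)+O_\prec(L^{\frac14}),\qquad Z(n)-Z(m)=-\bar S_{[m,n)}+O_\prec(L^{\frac14}).
\end{equation}
\end{lem}

\begin{proof}
From $|u(x)|\le\Cc\jb x^{1/2}$ we get $|X(t)|\le\Cc\jb t^2$. Hence any field $f\preceq1$ satisfies
\begin{equation}\label{eq:speed}
|f(X(t))|\le\Cc\jb t^\eta.
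\end{equation}
The same bound holds for $X_2(t)=-\varphi(X(t))$, by Proposition~\ref{prop:CGQ}.

\step1 Proof that, for $f\preceq1$ and integers $0\le m\le n\le CL$,
\begin{equation}\label{eq:compare}
\int_\R\big|\mathbf 1_{[T_m,T_n]}(t)-\chi_{[m,n)}(X(t))\big|\,|f(X(t))|\,dt\prec1.
\end{equation}
The function $P(t):=p(X(t))/\bar b_{22}$ is increasing, and $F(X(t))=P(t)\bar F_{e_2}e_1$. Proposition~\ref{prop:CGQ} gives $|X(t)-P(t)e_1|\le\Cc\jb{X(t)}^\eta$. Thus $X_1$ is increasing up to this error. It follows that $t-T_n$ has the sign of $X_1(t)-n$ whenever $|X_1(t)-n|\ge\Cc L^\eta$, and likewise for $m$. The integrand in~\eqref{eq:compare} therefore vanishes unless $X_1(t)$ is within distance $\Cc L^\eta$ of $m$ or $n$. By Lemma~\ref{lem:line} and a union bound, $\int(\chi_j|f|)(X(t))\,dt\le\Cc\jb j^\eta$ for all $j\in\Z$, and~\eqref{eq:compare} follows.

\step2 Conclusion.\\
We use~\eqref{eq:compare} with $f=1$ and $f=\Div\nu$. As $\nabla\chi_{[m,n)}$ is supported near $\{x_1=m\}\cup\{x_1=n\}$, we get
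\[T_n-T_m=S_{[m,n)}+O_\prec(1),\qquad N(T_n)-N(T_m)=-S'_{[m,n)}+O_\prec(1).\]
Cut $[0,n)$ into dyadic intervals, and apply Proposition~\ref{prop:conc} and Lemma~\ref{lem:cancel} to each of them at its own scale. With $L=n$ and $t_n:=\E[T_n]$, this yields
\[T_n\prec n,\qquad T_n-t_n\prec n^{\frac12},\qquad N(T_n)\prec n^{\frac12}.\]
By~\eqref{eq:speed}, $X_1(t_n)-n=X_1(t_n)-X_1(T_n)\prec n^{1/2}$. Taking expectations gives $t_n-n\prec n^{1/2}$, hence $T_n-n\prec n^{1/2}$. Using~\eqref{eq:speed} again, we find $Z(n),N(n)\prec n^{1/2}$. Stationarity of increments, a union bound over pairs of integers, and~\eqref{eq:speed} then give~\eqref{eq:holder}.

Finally, $n-T_n=Z(T_n)=Z(n)+O_\prec(L^{1/4})$ by~\eqref{eq:holder}. Subtracting the same identity for $m$ and centering gives~\eqref{eq:ZS}.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{th:tracer}(i)]
Set $V(t):=\E[Z(t)^2]$. For integers $m,n\ge1$, take $L=m+n$, $\theta=\frac12$ and $r=L^{1/2}$. By Proposition~\ref{prop:mart} and~\eqref{eq:ZS}, the increments of $-Z$ over $[L,L+m]$ and $[L+m,2L]$ agree up to $O_\prec(L^{1/4})$ with two orthogonal martingale increments. They are of size $O_\prec(L^{1/2})$. By stationarity,
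\[|V(m+n)-V(m)-V(n)|\le C_\eta(m+n)^{\frac34+\eta}.\]
Hence $V_\infty(n):=\lim_i2^{-i}V(2^in)$ exists, is additive, and differs from $V(n)$ by at most $C_\eta n^{3/4+\eta}$. We define $\bar D\ge0$ by $V_\infty(n)=2\bar Dn$. Non-integer times are handled by~\eqref{eq:holder}. That $\bar D>0$ is shown in Proposition~\ref{prop:positive}, whose proof does not use the rest of this section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tracer}(ii)]
Let $\ell:=\lfloor L^{1/20}\rfloor$, $r:=\ell^{1/2}$ and $m_i:=\lceil\theta L\rceil+i\ell$. As long as $m_{i+1}\in\Jc$, set $I_i:=[m_i,m_{i+1})$ and $\Delta_i:=M_{m_{i+1}}-M_{m_i}$. By Propositions~\ref{prop:conc} and~\ref{prop:mart},
\[\Delta_i\prec\ell^{\frac12},\qquad\Delta_i^2=\bar S_{I_i}^2+O_\prec(\ell^{\frac34}).\]
In particular, $L^{-1/2}\max_i|\Delta_i|\to0$ in mean square. By Lemma~\ref{lem:local}(i), $\ell^{-8}\bar S_{I_i}^2$ is the first member of a pair that is local at $m_i$. For $0\le t\le\frac1{2\theta}$, Proposition~\ref{prop:conc} thus gives
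\[\sum_{i<Lt/\ell}\big(\Delta_i^2-\E[\Delta_i^2]\big)\prec\ell^8L^{\frac12}+L\ell^{-\frac14}\le CL^{1-\frac1{80}}.\]
By Proposition~\ref{prop:mart} and Lemma~\ref{lem:time},
\begin{equation}\label{eq:unif}
\sup_{0\le t\le\frac1{2\theta}}\Big|\sum_{i<Lt/\ell}\Delta_i+Z(\theta L+Lt)-Z(\theta L)\Big|\prec L^{\frac12-\frac1{80}}.
\end{equation}
By orthogonality and part~(i), this implies $\sum_{i<Lt/\ell}\E[\Delta_i^2]=2\bar DLt+o(L)$. Hence $L^{-1}\sum_{i<Lt/\ell}\Delta_i^2\to2\bar Dt$ in probability.

This and the negligibility of $\max_i|\Delta_i|$ are the two hypotheses of McLeish's invariance principle for martingale arrays~\cite{McLeish}. They persist, and the $\Delta_i$ remain martingale differences, if we condition on events $A_L\in\Gc$ with $\liminf\Pm[A_L]>0$. In view of~\eqref{eq:unif}, we conclude that
\begin{equation}\label{eq:condCLT}
L^{-\frac12}\big(Z(\theta L+Lt)-Z(\theta L)\big)\to(2\bar D)^{\frac12}\mathsf B_t\qquad\text{in law under }\Pm[\,\cdot\,|A_L],
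\end{equation}
in $C([0,\frac1{2\theta}])$. We now take no conditioning and $L=\e^{-2}$. Since $Z$ has stationary increments, $\theta$ is arbitrary, and $|X_2(t)|\le\Cc\jb t^\eta$, part~(ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:plume}]
As the $L^2$ norm is conserved, we may assume $c^\circ,\phi\in C_c(\R^2)$. Let $L:=t/\e^2$, let $X^x$ be the trajectory starting from $x$, and set $W^x:=X^x(L)-x-Le_1$. The flow preserves area, so
\[\int c_\e\big(t,x+\tfrac t\e e_1\big)\phi(x)\,dx=\int c^\circ(x)\,\phi\big(x+\e W^{x/\e}\big)\,dx.\]
The law of $W^x$ does not depend on $x$. By Theorem~\ref{th:tracer}(ii), the expectation of this integral converges to $\int\bar c(t)\phi$. To show that its variance tends to zero, it suffices by dominated convergence to prove that $\e W_1^{x/\e}$ and $\e W_1^{x'/\e}$ are asymptotically independent when $x_2\ne x_2'$.

By stationarity, we may start the two tracers from $0$ and $x^*:=(x'-x)/\e$. Both $|x^*|$ and $|x_2^*|$ are of order $L^{1/2}$. We mark with a star the quantities computed from the translated noise $\xi(x^*+\cdot)$. Let $I:=\Z\cap[\theta L,L)$, and let $r$ be as in the previous proof. For $y\in U_r$, Lemma~\ref{lem:cancel} applied at $y-x^*$ gives $D_yS_I^*\prec L^{-1/4}$. By~\eqref{eq:poincare},
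\[\bar S_I^*-\E[\bar S_I^*|\Gc]\prec(rL)^{\frac12}L^{-\frac14}\le L^{\frac13}.\]
In view of~\eqref{eq:ZS}, the variable $L^{-1/2}(Z^*(L)-Z^*(\theta L))$ thus agrees with a $\Gc$-measurable variable up to a vanishing error. We apply~\eqref{eq:condCLT} with $A_L$ a sublevel set of the latter. This shows that $L^{-1/2}(Z^*(L)-Z^*(\theta L))$ and $L^{-1/2}(Z(L)-Z(\theta L))$ are asymptotically independent. Since $L^{-1}\E[Z(\theta L)^2]\to2\bar D\theta$, we conclude by letting $\theta\downarrow0$.
\end{proof}

\section{Non-degeneracy of the spreading}\label{sec:lower}
This section completes the proof of Theorem~\ref{th:tracer}.

\subsection{Longitudinal spreading}
We construct perturbations of the medium that delay the tracer but, to first order, leave the flow unchanged outside a compact set. They are an infinitesimal version of the neutral inclusions of the theory of composites~\cite{Milton}.

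\begin{prop}\label{prop:positive}
We have $\bar D>0$.
\end{prop}

\begin{proof}
Assume that $\bar D=0$. Take $\theta=\frac15$, and write $S:=S_\Jc$ and $U:=U_r$ with $r=L^{1/16}$. We shall bound $\E\int_U|D_yS|^2dy$ from above and from below in incompatible ways.

\step1 Proof that, for large $L$,
\begin{equation}\label{eq:upper}
\E\int_U|D_yS|^2dy\le L^{\frac{15}{16}}.
\end{equation}
By Theorem~\ref{th:tracer}(i) and~\eqref{eq:ZS}, we have $\|S-\E[S]\|_2\le C_\eta L^{3/8+\eta}$. The function $D_{y'}w_y$ solves~\eqref{eq:w} with $f=b(k_{y'}\nabla w_y+k_y\nabla w_{y'}-k_yk_{y'}\nabla\psi)$. By Proposition~\ref{prop:green},
\[D_{y'}w_y\preceq\jb{y-y'}^{-2}\big(\kappa(x,y)+\kappa(x,y')\big).\]
By~\eqref{eq:rule}, $D_{y'}D_ys_j=[\chi_jw_yw_{y'}]_2+[\chi_jD_{y'}w_y]_1$. Summing the bounds of Lemma~\ref{lem:line} over $j$, we obtain for $y,y'\in U$,
\[D_{y'}D_yS\prec\jb{y-y'}^{-2}+\sum_{j\in\Jc}\jb{y-z_j}^{-1}\jb{y'-z_j}^{-1}\prec\jb{y-y'}^{-1}.\]
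Also $D_yS\prec1$ on $U$. Expanding $S$ in Wiener chaos with respect to $\xi|_U$ and using the Cauchy--Schwarz inequality, we get
\[\E\int_U|DS|^2\le\|S-\E[S]\|_2\Big(\E\int_U|DS|^2+\E\iint_{U\times U}|D^2S|^2\Big)^{\frac12}\le C_\eta L^{\frac38+2\eta}(rL)^{\frac12},\]
which gives~\eqref{eq:upper}.

\step2 Neutral perturbations: almost surely, there are $g_\circ,w_\circ\in C_c^\infty(\R^2)$ with
\begin{equation}\label{eq:neutral}
\Div(b\nabla w_\circ)=\Div(bg_\circ\nabla\psi),\qquad[w_\circ]_1=1.
\end{equation}
By Theorem~\ref{th:invert}, we may use $(p,\psi)$ as global coordinates. The equation becomes
\[\partial_p(b^2\partial_pw_\circ)+\partial_\psi^2w_\circ=\partial_\psi g_\circ.\]
It has a compactly supported solution $g_\circ$ as soon as $\int b^2\partial_pw_\circ\,d\psi=0$ for all $p$. Fix a nonzero $\beta\in C_c^\infty((1,2))$ with $\beta\ge0$. For $w\in C_c^\infty(\R^2)$, this condition is met by
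\[w_\circ:=w-\alpha(p)\beta(\psi),\qquad\alpha(p):=\int_{-\infty}^p\frac{\int b^2\partial_pw\,d\psi}{\int b^2\beta\,d\psi}.\]
The function $w_\circ$ has compact support if $\alpha(+\infty)=0$, and $[w_\circ]_1=[w]_1$. The linear form $w\mapsto\alpha(+\infty)$ has a smooth density, whereas $w\mapsto[w]_1$ is nonzero and supported on a curve. So the second form does not vanish on the kernel of the first, and~\eqref{eq:neutral} follows. Taking for $w$ a combination of two elements of a fixed countable dense set, we can choose $g_\circ,w_\circ$ as measurable functions of $G$.

\step3 Tightness. Set $\|g\|_*:=\sup_x\jb x^4(|g|+|\nabla g|)(x)$. We claim that there is $K<\infty$ such that, for large $L$ and each $t\in[L,2L]$, with probability at least $\frac9{10}$,
\begin{equation}\label{eq:tight}
|\partial_gS|\le K\|g(X(t)+\cdot)\|_*\qquad\text{for all }g\in\Sc.
\end{equation}
By~\eqref{eq:green} and Lemma~\ref{lem:time}, there is an almost surely finite $K_0$ such that, for all $x$, $s$ and $g$,
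\begin{gather*}
|u(x)|+|\nu(x)|\le K_0\jb x^{\frac1{20}},\qquad|\nabla\partial_g\psi(x)|\le K_0\|g\|_*\jb x^{-\frac{19}{10}},\\
K_0^{-1}\jb s\le\jb{X(s)}\le K_0\jb s,\qquad|N(s)|\le K_0\jb s^{\frac23}.
\end{gather*}
The same bounds hold for the medium seen from $X(t)$, with a constant $K_t$ that has the law of $K_0$. Set $A(s):=\int_t^s\Div(\chi_\Jc\nu)(X(s'))\,ds'$. By Lemma~\ref{lem:time} and~\eqref{eq:compare}, the following hold with probability tending to one, uniformly in $t$:
\begin{enumerate}[---]
\item $|X(s)-se_1|\le L^{2/3}$ for $s\in[0,6L]$, and $\chi_\Jc$ vanishes near $X(s)$ for all other $s$;
\item $A(s)=N(s)-N(t)$ for $|s-t|\le L/2$, and $|A(s)|\le(L/2)^{2/3}$ for all $s$.
\end{enumerate}
In that case $|A(s)|\le(1+K_t)\jb{s-t}^{2/3}$. Let $w:=\partial_g\psi$ with $\|g(X(t)+\cdot)\|_*=1$. Since $w(0)=0$, an integration by parts in time gives
\[\partial_gS=-[\Div(w\chi_\Jc\nu)]_0=-A(6L)\,w(X(6L))+\int_0^{6L}\big((A(s)u-\chi_\Jc\nu)\cdot\nabla w\big)(X(s))\,ds.\]
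The integrand is at most $C(K_t)\jb{s-t}^{2/3+1/20-19/10}$, which is integrable on $\R$. We can join $0$ to $X(6L)$ by a path of length at most $CL$ that stays at distance at least $L/2$ from $X(t)$. Hence the boundary term is at most $C(K_t)L^{2/3-9/10}$. This proves~\eqref{eq:tight}.

\step4 Conclusion.\\
Since the Fourier transform of $k$ does not vanish, $\{k*h:h\in C_c^\infty\}$ is dense in $\Sc$. We can thus choose $h_\circ\in C_c^\infty$, measurably in $G$, with $\|g_\circ-k*h_\circ\|_*\le\frac1{2K}$. Fix $\varrho$ such that, with probability at least $\frac9{10}$, the functions $w_\circ,h_\circ$ are supported in $B_\varrho(0)$ and $\|h_\circ\|_{L^2}\le\varrho$.

For $t\in[L,2L]$, let $g^t,w^t,h^t$ be these functions for the medium seen from $X(t)$, translated so as to be centered at $X(t)$. For large $L$, the following hold simultaneously with probability at least $\frac12$:
\begin{enumerate}[---]
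\item the bound~\eqref{eq:tight}, and the above conditions involving $\varrho$ for $w^t$ and $h^t$;
\item the ball $B_\varrho(X(t))$ is contained in $U\cap\{\chi_\Jc=1\}$;
\item for all $y\in U$, the tracer spends a time at most $L^{1/32}$ in $B_\varrho(y)$, by Lemma~\ref{lem:line}.
\end{enumerate}
On this event, uniqueness for~\eqref{eq:w} gives $\partial_{g^t}\psi=w^t$, so that $\partial_{g^t}S=[w^t]_1=1$. Therefore
\[\tfrac12\le|\partial_{k*h^t}S|=\Big|\int h^t(y)\,D_yS\,dy\Big|\le\varrho\Big(\int_{B_\varrho(X(t))}|D_yS|^2dy\Big)^{\frac12}.\]
We square, integrate over $t\in[L,2L]$ and take expectations. This yields $L/(8\varrho^2)\le L^{1/32}\,\E\int_U|D_yS|^2dy$, which contradicts~\eqref{eq:upper}.
\end{proof}

\subsection{Transverse spreading}
\begin{proof}[Proof of Theorem~\ref{th:tracer}(iii)]
We have $X_2(T_L)=-\varphi(L,X_2(T_L))$. Proposition~\ref{prop:CGQ}, applied around $Le_1$, gives $|X_2(T_L)+\varphi(Le_1)|\le\Cc\jb{X_2(T_L)}^{1/2}$. Hence
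\[\|X_2(T_L)\|_q\le C_q\log^{\frac12}L,\qquad\|X_2(T_L)+\psi(Le_1)\|_2\le C\log^{\frac14}L.\]
It remains to show that $\|\psi(Le_1)\|_2\ge\frac1C\log^{1/2}L$.

Let $W_\circ\in C_c^\infty(B_1(0))$ be equal to $1$ near the origin. For a large constant $\Lambda$ and $n:=\lfloor\frac12\log_2L\rfloor$, set
\[W(x):=\sum_{i=1}^nW_\circ(2^{-i}x_1/\Lambda,\,2^{-i}x_2),\qquad h:=\partial_2W\Big/\!\int k,\qquad g:=k*h.\]
Then $\|h\|_{L^2}^2\le C_\Lambda n$. The function $w:=W+\varphi\,\partial_2W-n$ vanishes at $0$, and it equals $-n$ at $Le_1$ for large $L$. The difference $\partial_g\psi-w$ solves~\eqref{eq:w} with
\[f=-b\,(\partial_1W)e_1+b\big((g-\partial_2W)\nabla\psi-\varphi\nabla\partial_2W\big).\]
We estimate its value at $Le_1$ by Proposition~\ref{prop:green}. The $i$th term of $\partial_1W$ is $O(2^{-i}/\Lambda)$ on a centered rectangle with sides of order $\Lambda2^i$ and $2^i$, so it contributes at most $C\Lambda^{-1}\log\Lambda$. The second part of $f$ is $\preceq C_\Lambda\jb x^{-3/2}$, so it contributes at most $C_\Lambda$. Choosing first $\Lambda$ and then $L$ large, and using Gaussian integration by parts, we obtain
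\[\tfrac n2\le|\E[\partial_g\psi(Le_1)]|=|\E[\psi(Le_1)\,\xi(h)]|\le(C_\Lambda n)^{\frac12}\|\psi(Le_1)\|_2.\qedhere\]
\end{proof}

\section{Quantitative invertibility of corrected harmonic coordinates}\label{sec:invert}
It remains to establish the planar results on which everything above rests. To a $b$-harmonic function $w$ on a disk we associate the map $F[w]:=(\tilde w,w)$, where $\nabla\tilde w=b\nabla^\bot w$. Its differential has singular values $b|\nabla w|$ and $|\nabla w|$, and determinant $b|\nabla w|^2$. We use the argument principle in the following form, which underlies~\cite{AN01,AN18}; see also~\cite[Chapters~5 and~16]{AIM}.
\begin{quote}
Let $b>0$ be smooth, and let $w$ be $b$-harmonic near $\overline{B_R(x)}$. If $F[w]-F[w](x)$ does not vanish on $\partial B_R(x)$ and has winding number one there, then $x$ is its only zero in $B_R(x)$, and $\nabla w(x)\ne0$.
\end{quote}
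Indeed, $F[w]$ is quasiregular, so each zero has positive index, and the index is at least two at a critical point of $w$.

\subsection{Invertibility and Green function}
We first argue deterministically. Call a smooth function $G$ \emph{regular} if
\begin{enumerate}[---]
\item $\|G\|_{C^n(B(x))}=o(\log|x|)$ as $|x|\uparrow\infty$, for all $n$;
\item there are $e^{-G}$-harmonic functions $\psi_e$, linear in $e$, such that $F_e:=F[\psi_e]$ satisfies $F_e(0)=0$ and $F_e(x)-\bar F_ex=O(|x|^{1/2})$.
\end{enumerate}
By Gaussian tail bounds and Proposition~\ref{prop:CGQ}, our random field is almost surely regular. Since $\det\bar F_e=e\cdot\bar be$, there is $c_0>0$ such that $|\bar F_eh|\ge2c_0|e||h|$ for all $e,h\in\R^2$. For a regular $G$, let $r_*(x)$ be the smallest $r\ge1$ such that
\begin{equation}\label{eq:rstar}
|F_e(x+h)-F_e(x)-\bar F_eh|\le c_0|e||h|\qquad\text{for all $e$ and all }|h|\ge r.
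\end{equation}
In the random setting, $r_*$ is stationary and has all moments.

\begin{lem}\label{lem:rouche}
Let $G$ be regular and set $\Psi:=(\psi_{e_1},\psi_{e_2})$. For all $e\ne0$, the map $F_e$ is a diffeomorphism of $\R^2$. Moreover, if $R\ge r_*(x)$ and $w$ is $b$-harmonic near $\overline{B_R(x)}$, then
\begin{equation}\label{eq:rouche}
|\nabla w(x)|\le\frac{|\nabla\Psi(x)|}{c_0R}\max_{\partial B_R(x)}\big|F[w]-F[w](x)\big|.
\end{equation}
\end{lem}

\begin{proof}
By~\eqref{eq:rstar}, the map $F_e-F_e(x)$ has modulus at least $c_0|e|R$ and winding number one on $\partial B_R(x)$, for every $R\ge r_*(x)$. By the argument principle, $F_e$ is injective and $\nabla\psi_e$ never vanishes. Being proper, $F_e$ is a diffeomorphism.

In particular, the matrix $\nabla\Psi(x)$ is invertible, so there is $e$ with $\nabla\psi_e(x)=\nabla w(x)$. If the maximum in~\eqref{eq:rouche} were smaller than $c_0|e|R$, then $F[\psi_e-w]-F[\psi_e-w](x)$ would have winding number one on $\partial B_R(x)$. This is impossible, as $x$ is a critical point of $\psi_e-w$. Hence the maximum is at least $c_0|e|R$, which gives~\eqref{eq:rouche}.
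\end{proof}

\begin{lem}\label{lem:path}
Let $G$ be regular. Then the functions $\psi_e$ are unique, and~\eqref{eq:w} has a unique solution. For all $g\in\Sc$, the function $G+g$ is regular, with growth bounds that are locally uniform in $g$. The corresponding $\psi_e$ depends smoothly on $g$, in the energy norm and in $C^\infty_{\mathrm{loc}}$.
\end{lem}

\begin{proof}
Letting $R\uparrow\infty$ in~\eqref{eq:rouche}, we see that an entire $b$-harmonic function with $F[w]=o(|x|)$ is constant. This gives the uniqueness of $\psi_e$.

Next, $a$ and $b$ are $O(\jb x^\eta)$. If $\int b|\nabla w|^2<\infty$ or $\int a|\nabla w|^2<\infty$, then $\int_{B_R(0)}|\nabla w|^2=O(R^\eta)$. In the plane, the Poincar\'e inequality on dyadic balls then shows that $\|w\|_{L^2(B(x))}=O(\jb x^\eta)$. We apply this to a $b$-harmonic function of finite energy and to its conjugate. By interior regularity and the Liouville property above, the function is constant. This proves uniqueness for~\eqref{eq:w}, and existence follows from the Lax--Milgram theorem.

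Finally, for $g\in\Sc$, let $w$ be the Lax--Milgram solution of
\[\Div(be^{-g}\nabla w)=\Div\big(b(1-e^{-g})\nabla\psi_e\big),\qquad w(0)=0.\]
Then $\psi_e+w$ is $be^{-g}$-harmonic. By the same growth estimate, this function and its conjugate differ from $\psi_e$ and $p_e$ by $O(\jb x^{1/2})$. The solution $w$ depends analytically on $g$ in the energy norm, and hence smoothly in $C^\infty_{\mathrm{loc}}$.
\end{proof}

Inequality~\eqref{eq:rouche} is a short planar substitute for the large-scale regularity theory of~\cite{BFO,CGQ}. We combine it with a duality argument as in~\cite{BGO}.

\begin{proof}[Proof of Proposition~\ref{prop:green}]
We start with a mean-value inequality.

\step1 There is a stationary field $\Kc$ with all moments such that, if $R\ge1$ and $w$ is $b$-harmonic in $B_R(x)$,
\begin{equation}\label{eq:mean}
|\nabla w(x)|\le\frac{\Kc(x)}R\Big(\int_{B_R(x)}b|\nabla w|^2\Big)^{\frac12}.
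\end{equation}
For $R\le2r_*(x)$, this is interior regularity in $B(x)$. Let $R>2r_*(x)$. The conjugate $\tilde w$ is $a$-harmonic, so both components of $F[w]$ obey the maximum principle. The maximum in~\eqref{eq:rouche} over a circle is thus bounded by the integral of $(1+b)|\nabla w|$ along that circle. Averaging over radii in $(R/2,R)$, we get
\[|\nabla w(x)|\le C|\nabla\Psi(x)|\Big(\fint_{B_R(x)}(a+b)\Big)^{\frac12}\Big(\fint_{B_R(x)}b|\nabla w|^2\Big)^{\frac12}.\]
The supremum over $R$ of the first average has all moments, by the maximal ergodic theorem.

\step2 Conclusion.\\
By a partition of unity, we may assume that $f$ is supported in $B(y)$ for some $y\in\Z^2$. If $|x-y|\le12$, then~\eqref{eq:green} follows from the energy estimate and interior regularity. Otherwise, let $R:=|x-y|/3$, let $x'\in B_2(x)$, and set $E:=\int_{B_R(x')}b|\nabla w|^2$. Let $w^*$ solve~\eqref{eq:w} with $f$ replaced by $\mathbf 1_{B_R(x')}b\nabla w$. This function has energy at most $E$, and it is $b$-harmonic in $B_R(y')$ for all $y'\in B(y)$. By~\eqref{eq:mean},
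\[E=\int b\nabla w^*\cdot\nabla w=\int f\cdot\nabla w^*\le R^{-1}E^{\frac12}\int\Kc|f|.\]
Applying~\eqref{eq:mean} to $w$, we deduce $|\nabla w(x')|\le\Kc(x')R^{-2}\int\Kc|f|$. Interior regularity in $B_2(x)$ gives~\eqref{eq:green}.

The moment bound on $\nabla w$ follows by H\"older's inequality. For the bound on $w$, we integrate the contribution of each $y$ along a deterministic path from $0$ to $x$. The metric $\jb{\cdot-y}^{-2}|dx|$ is comparable to the spherical metric, so the path can be chosen with length at most $C\kappa(x,y)$ in that metric. The derivatives of $w$ are covered since $\jb{x-y}^{-2}\le\kappa(x,y)$.
\end{proof}

\subsection{Negative moments of the velocity}
\begin{proof}[Proof of Theorem~\ref{th:invert}]
The first assertion is contained in Lemma~\ref{lem:rouche}. For the second, we fix $q\ge1$ and show that $\Pm[|u(0)|\le e^{-t}]\le C_qe^{-qt}$ for large $t$. Let $0<\beta\le\alpha\le1$ be small constants, to be chosen depending on $q$, and set
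\[r:=\alpha t,\qquad R:=e^{\beta t}.\]
We pass from scale $R$ to scale $r$ by the injectivity of $F$, and from scale $r$ to a point by the absence of critical points. All balls are centered at $0$, and the constants $C$ do not depend on $q,\alpha,\beta,t$.

\step1 The good event.\\
By Markov's inequality, with probability at least $\frac12$,
\begin{equation}\label{eq:typical}
\int_{B_{2r}}|\nabla G|^4\le Cr^2,\qquad\int_{B_R\setminus B_r}e^{|G(x)|}\,\frac{dx}{|x|^2}\le C\beta t.
\end{equation}
We apply the Gaussian isoperimetric inequality~\cite[Section~4.3]{Bogachev}. Outside an event of probability at most $e^{-qt}$, we can write $G=G_0+g$, where $G_0$ satisfies~\eqref{eq:typical} and $g=k*h$ with $\|h\|_{L^2}^2\le2qt$. In particular,
\[\|g\|_{H^1}^2+\|\nabla g\|_{L^4}^2\le Cqt.\]
Since $r_*(0)$ has all moments and $u,b\preceq1$, we may also assume that $r_*(0)\le R$ and $\sup_{B_{2r}}(|u|+b)\le e^{\beta t}$, after removing an event of probability $O(e^{-qt})$. In particular, $|F|\ge c_0R\ge1$ on $\partial B_R$.

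\step2 Proof that $\sup_{B_r}|u|\ge e^{-4\alpha t}$.\\
For $\omega\in\mathbb S^1$, we have $\sup_{s\ge r}g(s\omega)^2\le r^{-1}\int_r^\infty(g^2+|\nabla g|^2)(s\omega)\,s\,ds$. The integral of the right-hand side over $\omega$ is at most $Cq/\alpha$. Together with~\eqref{eq:typical} for $G_0$, this gives a set $O\subset\mathbb S^1$ of length at least $\pi$ such that, for $\omega\in O$,
\[\int_r^Re^{|G(s\omega)|}\,\frac{ds}s\le Ce^{C\sqrt{q/\alpha}}\beta t\le\alpha t,\]
provided that $\beta$ is small enough in terms of $\alpha$ and $q$.

We now use the classical length--area method. Write $\sup_{B_r}|F|=e^{-\lambda}$, assume that $\lambda>0$, and set $\mathcal A:=\{e^{-\lambda}\le|F|\le1\}$. The operator norm of $\nabla F$ satisfies $|\nabla F|^2=e^{|G|}\det\nabla F$. Along each ray with direction in $O$, the Cauchy--Schwarz inequality thus gives
\[\lambda^2\le\Big(\int_r^R\mathbf 1_{\mathcal A}\frac{|\nabla F|}{|F|}\,ds\Big)^2\le\alpha t\int_r^R\mathbf 1_{\mathcal A}\frac{\det\nabla F}{|F|^2}\,s\,ds.\]
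As $F$ is injective, we have $\int_{\mathcal A}|F|^{-2}\det\nabla F\le2\pi\lambda$. Integrating over $O$ yields $\lambda\le2\alpha t$, which also holds if $\lambda\le0$. Since $F(0)=0$, we have $e^{-\lambda}\le re^{\beta t}\sup_{B_r}|u|$, and the claim follows for large $t$.

\step3 Conclusion.\\
We use the similarity principle of Bers and Vekua. The complex function $f:=\partial_1\psi-i\partial_2\psi$ has modulus $|u|$ and does not vanish. As $\triangle\psi=\nabla G\cdot\nabla\psi$, it satisfies $|\bar\partial f|\le\frac12|\nabla G||f|$. Let $\gamma$ be the Cauchy transform of $\mathbf 1_{B_{2r}}\bar\partial f/f$. By H\"older's inequality and Step~1,
\[\sup_{B_{2r}}|\gamma|\le Cr^{\frac12}\|\nabla G\|_{L^4(B_{2r})}\le C\big(r+(rqt)^{\frac12}\big)\le C(\alpha q)^{\frac12}t.\]
The function $fe^{-\gamma}$ is holomorphic and zero-free in $B_{2r}$, so $\log|u|-\operatorname{Re}\gamma$ is harmonic there. It is at most $C(\alpha q)^{1/2}t$ in $B_{2r}$ by Step~1. It is at least $-C(\alpha q)^{1/2}t$ at some point of $\overline{B_r}$ by Step~2. Harnack's inequality gives $\log|u(0)|\ge-C(\alpha q)^{1/2}t$, which exceeds $-t$ if $\alpha$ is small enough.
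\end{proof}

\end{document}
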